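\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{On Smooth Limits of Cubic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{abstract}
We prove that a compact complex manifold of dimension at least three which is a limit of smooth cubic hypersurfaces is itself a cubic hypersurface. The limit is not assumed to be projective or K\"ahler. The same holds for intersections of two quadrics.

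The corresponding statements in degrees one and two are theorems of Y.-T.\ Siu and J.-M.\ Hwang, and the case of cubic threefolds is due to I.\ Nakamura. In degree four the statement is false.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the compact complex manifolds to which smooth cubic hypersurfaces can specialize. By a smooth family we mean a proper holomorphic submersion $\pi\colon\fX\to\Delta$ with connected fibres $X_t$ over a disc centred at $0\in\C$.

\begin{thm}\label{main}
Let $\pi\colon\fX\to\Delta$ be a smooth family with fibres of dimension $n\geq 3$. If $X_{t_\nu}$ is isomorphic to a cubic hypersurface in $\PP^{n+1}$ for all members of some sequence $t_\nu\to 0$, then so is $X_0$.
\end{thm}

In this situation $X_0$ is called a smooth limit, or a global deformation, of cubics. Small deformations of smooth cubics are cubics. So if one fibre of a smooth family is a cubic of dimension at least $3$, then all fibres are. The proof also gives a second result.

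\begin{thm}\label{second}
For $n\geq 3$, every smooth limit of complete intersections of two quadrics in $\PP^{n+2}$ is a complete intersection of two quadrics in $\PP^{n+2}$.
\end{thm}

If $X_0$ is known to be projective, both theorems follow from Fujita's classification of del Pezzo manifolds \cite{Fuj}. Projectivity is the whole difficulty, because it can be lost in a smooth limit \cite{Hir}, even in a limit of canonically polarized manifolds \cite{Li}. Theorem \ref{main} settles the case $d=3$ of the following problem.

\begin{que}\label{question}
For which degrees $d$ is every smooth limit of hypersurfaces of degree $d$ and dimension $n\geq3$ again such a hypersurface?
\end{que}

Mori \cite{Mor} gave counterexamples for all composite $d$ and asked about prime $d$. For projective limits, Ottem and Schreieder \cite{OS} answered Mori's question affirmatively for quintics and for septic threefolds. When the limit is an arbitrary compact complex manifold, the answer is affirmative for $d=1$ by Siu \cite{Siu} and for $d=2$ by Hwang \cite{Hwa}. Primes $d\geq 5$ are not treated here.

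For $n=3$, Theorem \ref{main} was proved by Nakamura \cite{Nak} and Theorem \ref{second} by Dorsch \cite[Proposition 1.2]{Dor}. These results rest on the structure theory of Moishezon threefolds of index two, see \cite[\S5.3]{Kol}. We know of no published proof of either theorem for any $n\geq4$.

Here is an outline of the argument. Put $X=X_0$. The hyperplane bundles of the fibres $X_{t_\nu}$ extend to a line bundle $\cL$ on $\fX$, and $L=\cL|_X$ is a big generator of $\Pic X$. The homogeneous coordinates extend to sections $s_0,\dots,s_N$ of $\cL$. We view them as functions on the $\C^*$-bundle $Y\to\fX$ attached to $\cL$. Let $c\geq 0$ be the least integer such that
\[
t^c\,\Omega_{Y/\Delta}\subset\sum_i\cO_Y\,ds_i
\]
at the general point of the central fibre $Y_0$. We show that this inclusion then holds everywhere, and that $c=0$. Hence the $s_i$ immerse $X$ in $\PP^N$, and the theorems follow.

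The first step (Lemma \ref{extension}) is to construct a smooth formal thickening of $Y$ on which the rescaled constant vector fields $t^c\,\partial/\partial x_i$ of $\C^{N+1}$ are regular. The obstructions lie in sheaves of projective dimension at most two, so they are detected on divisors of $X$. There they give rise to vector fields twisted by $L^{-a}$ with $a\geq2$, and such fields vanish.

In the second step (Lemma \ref{czero}) we suppose that $c>0$. As the equations have degree at most three, $X$ is then covered by lines which are orbits of these vector fields. The thickening supplies a normal form at the end point of a general line. From it we deduce that a certain meromorphic map from $X$ to a Grassmannian, which contracts the lines, is holomorphic at that point. Since $\Pic X=\Z L$, the map must be constant, and this produces a linear relation among the $s_i|_X$.

Two of the ideas have well-known antecedents. Vector fields twisted by $L^{-1}$ are the subject of the theorems of Mori--Sumihiro \cite{MS} and Wahl \cite{Wah}, and Lemma \ref{orbit} is a variant for big $L$. Limits of vector fields and of lines occur in \cite{Siu,Hwa}, and Hwang and Mok \cite{HM} use Picard number one to exclude foliations containing all lines. Our proof covers quadrics too, so it includes Hwang's theorem.

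\section{Notation and preliminary results}

In this section $X$ is a Moishezon manifold of dimension at least $3$ with $\Pic X=\Z L$ and $L$ big. We write $Y_0$ for the total space of $L^{-1}$ minus its zero section, and $\hat Z\subset Y_0$ for the preimage of a subset $Z\subset X$. Let $E$ be the Euler vector field of the $\C^*$-action. A function $g$ has \emph{weight} $j$ if $Eg=jg$, so functions of weight $j$ are sections of $L^j$. A vector field $\theta$ has weight $j$ if $[E,\theta]=j\theta$.

Meromorphic maps are always required to extend meromorphically to the obvious compactifications. For $Y_0$ this is $\PP(\cO_X\oplus L^{-1})$.

\begin{lem}\label{positive}
There are an analytic subset $B\subset X$ of codimension at least $2$ and a linear subsystem of some $|jL|$, $j\geq1$, which embeds $X\setminus B$ as an open subset of a projective manifold. Consequently:
\begin{enumerate}
\item $L\cdot C>0$ for every irreducible curve $C\not\subset B$;
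\item $H^0(D,L^{-i})=0$ for every prime divisor $D$ and every $i>0$;
\item every member of $|L|$ is a prime divisor.
\end{enumerate}
\end{lem}

\begin{proof}
Take a modification $X'\to X$ with $X'$ a projective manifold. It is an isomorphism over the complement of a set $B$ of codimension at least $2$. Push forward a very ample linear system from $X'$. This proves the first assertion and (1), and it shows that $L|_D$ is big, which gives (2). Every nonzero effective divisor belongs to some $|iL|$ with $i\geq 1$, whence (3).
\end{proof}

\begin{lem}\label{rank}
Let $s=(s_0,\dots,s_N)$ be linearly independent sections of $L$. A nonzero quadratic form $Q$ with $Q(s)=0$ has rank at least $5$.
\end{lem}

\begin{proof}
Otherwise, after a linear change of the $s_i$, one of the relations
\[
s_0^2=0,\qquad s_0s_1=0,\qquad s_0s_1=s_2^2,\qquad s_0s_1=s_2s_3
\]
holds. But the $s_i$ define pairwise distinct prime divisors.
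\end{proof}

\begin{lem}\label{orbit}
Let $Z\subset X$ be a closed analytic subset, and let $\theta$ be a holomorphic vector field on $\hat Z$ of weight $-a\leq-1$. Let $s$ be a tuple of sections of $L$ with $\theta(s)=0$, and let $y\in\hat Z$ satisfy $s(y)\neq0$. Then the integral curve $\varphi$ of $\theta$ with $\varphi(0)=y$ is defined on all of $\C$.

Assume moreover that $y\notin\hat B$ and $\theta(y)\neq0$. Then $a=1$, every section of $L^i$ restricts on $\varphi$ to a polynomial of degree at most $i$, and
\[
\gamma(z)=z\cdot\varphi(1/z)
\]
extends to a holomorphic map $\gamma\colon\C\to Y_0$ satisfying
\begin{equation}\label{ode}
z\,\gamma'(z)=(E-\theta)(\gamma(z)).
\end{equation}
\end{lem}

\begin{proof}
Fix a Hermitian norm on $L^{-1}$. By homogeneity and the compactness of $Z$, the derivative of $\|\cdot\|^a$ along $\theta$ is bounded. Thus
\[
\|\varphi(\tau)\|^a\leq C(1+|\tau|)
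\]
along rays from $0$. The norm is also bounded below, because $s\circ\varphi$ is a nonzero constant and $|s|\leq C\|\cdot\|$. So the curve stays in a compact set for bounded time, and it is defined on $\C$.

By the growth estimate, sections of $L^i$ restrict to polynomials of degree at most $i/a$. If $y\notin\hat B$, it follows that the projection of $\varphi$ to $X$ extends to a holomorphic map $\bar\varphi\colon\PP^1\to X$. Moreover $\varphi$ is a meromorphic section of $\bar\varphi^*L^{-1}$ without zeros or poles on $\C$. Its pole at infinity has order $\delta=\deg\bar\varphi^*L$.

If $\bar\varphi$ were constant, then $\varphi$ would be constant, whereas $\theta(y)\neq0$. Hence $\delta\geq1$ by Lemma \ref{positive}. The growth estimate gives $a\delta\leq1$. So $a=\delta=1$, and $\gamma$ extends. Equation \eqref{ode} follows by differentiation, since $\theta$ has weight $-1$.
\end{proof}

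We also need two elementary facts on formal power series.

\begin{lem}\label{fuchs}
Let $M$ be an $N\times N$ matrix over $\C[[z]]$. If the system $zx'=Mx$ has $N$ linearly independent solutions in $\C[[z]]^N$, then all eigenvalues of $M(0)$ are non-negative integers.
\end{lem}

\begin{proof}
The leading coefficient of a solution vanishing to order $w$ is an eigenvector of $M(0)$ for the eigenvalue $w$. A basis of solutions adapted to the order of vanishing therefore yields $N$ independent eigenvectors.
\end{proof}

\begin{lem}\label{injective}
A generically submersive holomorphic map $\Phi$ between germs of complex manifolds induces an injection of the completed local rings.
\end{lem}

\begin{proof}
By the chain rule, the kernel of $\Phi^*$ is closed under partial differentiation. It contains no unit, so it is zero.
\end{proof}

Two standard theorems will be used. By the Auslander--Buchsbaum formula, a coherent sheaf of projective dimension at most $i$ on a complex manifold has no nonzero local section whose support has codimension greater than $i$. By Fulton and Hansen \cite{FH}, an unramified morphism from an irreducible projective variety of dimension $n$ to $\PP^N$ is a closed embedding if $2n>N$.

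\section{Results concerning smooth limits}

From now on $\pi\colon\fX\to\Delta$ is a smooth family with fibres of dimension $n\geq3$, and $X=X_0$. We assume that there is a sequence $0\neq t_\nu\to0$ such that each $X_{t_\nu}$ is a complete intersection of $k$ hypersurfaces of degree $d$ in $\PP^N$, where $N=n+k$ and
\[
(k,d)\in\{(1,2),\ (1,3),\ (2,2)\}.
\]
The next lemma is standard; compare \cite[Lemmas 3.1 and 3.2]{Dor}.

\begin{lem}\label{setup}
After shrinking $\Delta$, there are a line bundle $\cL$ on $\fX$, sections $s=(s_0,\dots,s_N)$ of $\cL$, and forms $F_1,\dots,F_k$ of degree $d$ in $x_0,\dots,x_N$ with coefficients holomorphic in $t$, with the following properties.
\begin{enumerate}
\item $X$ is Moishezon, $L=\cL|_X$ is big, and $\Pic X=\Z L$.
\item The sections $s_i|_X$ are linearly independent, and so are the forms $F_j|_{t=0}$.
\item We have $F_j(s)=0$. For $t\neq0$ the $F_j$ define a smooth complete intersection, onto which $s$ maps $X_t$ isomorphically.
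\end{enumerate}
\end{lem}

\begin{proof}
The $X_{t_\nu}$ are Fano, so $-K_X$ is big by semicontinuity. Thus $X$ is Moishezon and has a Hodge decomposition. It is diffeomorphic to $X_{t_\nu}$, so $b_1(X)=0$ and $H^2(X,\Z)=\Z$. Hence $H^i(X,\cO_X)=0$ for $i=1,2$, and the same holds for $\fX$ after shrinking $\Delta$. The exponential sequence gives $\Pic\fX\simeq\Pic X\simeq\Z$. Let $\cL$ be the generator that restricts to the hyperplane bundles. This proves (1).

The sheaves $\pi_*\cL^i$ are torsion free, so we may take them to be free. Their formation commutes with base change outside a discrete set. So $\pi_*\cL$ has rank $N+1$, and we let $s$ be a basis. It restricts to independent sections on $X$, because a section vanishing on $X$ is divisible by $t$. The kernel of $\operatorname{Sym}^d\pi_*\cL\to\pi_*\cL^d$ is a saturated subsheaf of rank $k$. Let $F_1,\dots,F_k$ be a basis of it. Then (2) holds.

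The values of $t$ for which the conclusion of (3) fails form an analytic subset of $\Delta$. It does not contain $t_\nu$ for large $\nu$, so it is discrete.
\end{proof}

Let $Y$ be the total space of $\cL^{-1}$ minus its zero section. It is smooth over $\Delta$ with central fibre $Y_0$. Differentials and vector fields on $Y$ are taken relative to $\Delta$, and we write $\Omega=\Omega_{Y/\Delta}$. The cokernel of
\[
\cO_Y^{N+1}\to\Omega,\qquad a\mapsto a\cdot ds=\sum_ia_i\,ds_i,
\]
is supported on $Y_0$. Let $c\geq0$ be the least integer such that $t^c$ annihilates it \emph{at the general point of $Y_0$}.

Let $t^\mu$ be the highest power of $t$ dividing all the functions $(\partial F_j/\partial x_i)(s)$, and put
\[
\sigma=t^{-\mu}\Bigl(\frac{\partial F_j}{\partial x_i}(s)\Bigr)_{j,i}.
\]
This is a $k\times(N+1)$ matrix of functions of weight $d-1$. It satisfies $\sigma\cdot ds=0$ and $\sigma\cdot s=0$. For $t\neq0$ its rows are a basis of the relations among the $ds_i$.

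In the cubic case we write $F=F_1$, and $H(x)$ for the Hessian matrix of $F|_{t=0}$ at $x\in\C^{N+1}$. The quadratic form $\partial_xF|_{t=0}$ has Hessian $H(x)$. If $\mu>0$, this form vanishes on $s|_X$, so Lemma \ref{rank} gives
\begin{equation}\label{hessian}
H(x)=0\quad\text{or}\quad\operatorname{rank}H(x)\geq5\qquad\text{for all }x\in\C^{N+1}.
\end{equation}

\begin{lem}\label{gradient}
\begin{enumerate}
\item We have $\mu\leq c$, and $\mu=0$ if $d=2$.
\item Either $\sigma|_{Y_0}$ has rank $k$ outside a set of codimension at least $2$ in $Y_0$, or $d=3$ and
\[
\sigma|_{Y_0}=h\,\ell,\qquad \ell=(\ell_0,\dots,\ell_N),
\]
where $h,\ell_i\in H^0(X,L)$ and the $\ell_i$ do not all vanish on a common divisor.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d=2$. By Lemma \ref{rank}, every nonzero form in the span $\mathfrak q$ of the $F_j|_{t=0}$ has rank at least $5$. Suppose that the gradients of the $F_j$ are dependent along a prime divisor $D\subset X$. By Lemma \ref{positive}(3), the span $W$ of $s(\hat D)$ has codimension at most $1$ in $\C^{N+1}$.

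Each $s(y)$ with $y\in\hat D$ lies in the kernel of some nonzero $Q_y\in\mathfrak q$. A single form cannot serve for all $y$, as it would have rank at most $1$. So $k=2$, and $Q_y,Q_{y'}$ span $\mathfrak q$ for general $y,y'\in\hat D$. Then $s(y)$ and $s(y')$ are orthogonal for every form in $\mathfrak q$. Thus all these forms vanish on $W$ and have rank at most $2$, a contradiction. This proves the lemma for $d=2$.

Let $d=3$ and suppose that $\mu>c$. Near a general point of $Y_0$ we can write $t^c\,d\sigma_i=\sum_j a_{ij}\,ds_j$. On the other hand,
\[
t^\mu\,d\sigma_i=\sum_j(\partial_i\partial_jF)(s)\,ds_j.
\]
So the rows of the matrix $\bigl((\partial_i\partial_jF)(s)-t^{\mu-c}a_{ij}\bigr)$ are multiples of $\sigma$. Hence $H(s(y))$ has rank at most $1$ for all $y\in Y_0$, and it vanishes by \eqref{hessian}. The vectors $s(y)$ span $\C^{N+1}$, so $F|_{t=0}=0$, which is false. This proves (1).

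Now write $\sigma|_{Y_0}=h\ell$, where $h$ defines the divisorial part of the zero scheme. Since $\ell\cdot s=0$ on $X$, the vector $\ell$ is not constant. The weights of $h$ and $\ell$ add up to $2$. So either $h$ is constant or both weights are $1$.
\end{proof}

The formal thickening mentioned in the introduction will be described by the following jets. We write $\epsilon_0,\dots,\epsilon_N$ for the standard basis of $\Z^{N+1}$.

\begin{defn}
A \emph{$J$-jet} on an open set $U\subset Y$ is a family $g=(g_\alpha)_{|\alpha|\leq J}$ of holomorphic functions on $U$, indexed by $\alpha\in\Z_{\geq0}^{N+1}$, such that
\begin{equation}\label{jet}
t^c\,dg_\alpha=\sum_ig_{\alpha+\epsilon_i}\,ds_i\qquad\text{for }|\alpha|<J.
\end{equation}
We call $g$ a \emph{lift} of the function $g_0$.
\end{defn}

Over $t\neq0$ the map $s$ is an embedding. There the jets are locally just the families
\[
g_\alpha=t^{c|\alpha|}(\partial^\alpha G)(s,t),
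\]
where $G(x,t)$ is a holomorphic function. So jets can be multiplied by the Leibniz rule and substituted into holomorphic functions by the chain rule. These formulas introduce no denominators, so they produce jets across $t=0$ as well.

The functions $G=t^{-c-\mu}F_j$ define jets $f_1,\dots,f_k$ of all orders on $Y$, because $\mu\leq c$. They are lifts of $0$, and their components of order one are the rows of $\sigma$.

Both theorems follow from the next two lemmas, which are proved in Section \ref{proofs}.

\begin{lem}\label{extension}
For every $J$, every germ of a holomorphic function on $Y$ lifts to a $J$-jet.
\end{lem}

\begin{lem}\label{czero}
We have $c=0$.
\end{lem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{second}]
By Lemma \ref{czero} and the case $J=1$ of Lemma \ref{extension}, the $ds_i$ generate $\Omega$ everywhere. So $s\colon Y_0\to\C^{N+1}$ is an immersion. It has no zeros, since $s=ds(E)$. Hence $s$ defines an immersion $X\to\PP^N$. This map is finite, so $X$ is projective, and it is an embedding by the theorem of Fulton and Hansen.

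The image has degree $L^n=d^k$ and lies in the zero scheme of the $F_j|_{t=0}$. That scheme is a complete intersection of dimension $n$ and degree $d^k$; for $k=2$ note that the two quadrics are distinct and irreducible by Lemma \ref{rank}. It therefore equals $X$.
\end{proof}

\section{An example}

The number $c$ is defined at the general point of $X$. Nevertheless Lemma \ref{czero} fails if $X$ is allowed a single singular point.

Let $Q$ and $C$ be general forms of degrees $2$ and $3$ in $x_0,\dots,x_{n+1}$, and let $u$ be a further variable of weight $2$. Consider the family
\[
\{Q(x)=tu,\ C(x)=0\}\subset\PP(1,\dots,1,2)\times\Delta.
\]
For $t\neq0$ the fibre is the smooth cubic $\{C=0\}$. The central fibre is a cone over $\{Q=C=0\}$ and is smooth away from its vertex. Here $t\,du=dQ$ and $c=1$.

The vector field $\partial/\partial u$ on the central fibre has weight $-2$. Its orbits end at the vertex and have degree $\tfrac12$. In Lemma \ref{orbit} this is impossible because $L$ is a line bundle at the end point of the orbit, even if that point lies in the base locus.

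\begin{rem}
Mori's example in degree four is $\{Q(x)=tu,\ u^2=G(x)\}$ with $G$ a general quartic. The quartics $Q^2=t^2G$ specialize to a smooth double cover of a quadric. Here $c=0$ and $\mu=1$, so it is Lemma \ref{gradient} that breaks down.
\end{rem}

\section{Proof of the main lemmas}\label{proofs}

\subsection{Lifting functions to jets}

For $J\geq0$ let $S^J$ be the free $\cO_Y$-module of families $(g_\alpha)_{|\alpha|=J}$. For $J\geq 1$ define
\[
\delta_J\colon S^J\to S^{J-1}\otimes\Omega,\qquad
(g_\alpha)\mapsto\Bigl(\sum_ig_{\beta+\epsilon_i}\,ds_i\Bigr)_{|\beta|=J-1},
\]
and let $\cQ_J$ be its cokernel. Let $Y'\subset Y$ be the open set where $\sigma$ has rank $k$. Its complement is a proper analytic subset of $Y_0$.

Over $t\neq0$ the kernel of $\delta_J$ is the $J$-th symmetric power of the conormal bundle. A basis is given by the components of order $J$ of the monomials of degree $J$ in $f_1,\dots,f_k$. These sections are independent at every point of $Y'$, so they form a basis of $\ker\delta_J$ on $Y'$. By Hartogs' theorem they do so on all of $Y$. Hence
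\begin{equation}\label{pd}
\cQ_J\text{ has projective dimension}\leq2\text{ on }Y\text{ and}\leq1\text{ on }Y'.
\end{equation}

\begin{proof}[Proof of Lemma \ref{extension}]
The case $J=0$ is trivial. Let $J\geq1$ and assume that all germs lift to $(J-1)$-jets. Such a jet $g$ extends locally to a $J$-jet if and only if the class of $(t^c\,dg_\beta)_{|\beta|=J-1}$ in $\cQ_J$ is zero.

Suppose that $g_0=0$. Using the description of the kernels above, one order at a time, we can write $g=\sum f_jg^{(j)}$ with $(J-1)$-jets $g^{(j)}$. Since $f_j$ lifts $0$, the Leibniz formula for the components of order $J$ of this sum involves only components of the $g^{(j)}$ of order less than $J$. So $g$ extends.

The class in $\cQ_J$ therefore depends only on $g_0$. We denote it by $o(g_0)$. It vanishes over $t\neq0$, and we must show that it vanishes everywhere.

\smallskip
\emph{Step 1: $o(g_0)$ vanishes on $Y'$.} For $J=1$ it vanishes at general points of $Y_0$ by the definition of $c$. So it vanishes on $Y'$ by \eqref{pd}.

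Let $J\geq2$. Near a point of $Y'$ choose constant vectors $v_1,\dots,v_k\in\C^{N+1}$ such that the matrix $(\sigma\cdot v_j)_j$ is invertible. On a neighbourhood in $Y\times\C^k$ put
\[
\tilde s(y,w)=s(y)+t^c\sum_jw_jv_j.
\]
We can write $\epsilon_i=p+\sum_j\beta_jv_j$, with $p$ and $\beta_j$ holomorphic in $y$ and $\sigma\cdot p=0$. Lifting functions to $1$-jets, we get a well-defined holomorphic vector field
\[
\eta\colon g_0\mapsto\sum_lp_l\,g_{\epsilon_l},
\]
and $\eta(s)=t^cp$. So $\tilde\theta_i=\eta+\sum_j\beta_j\,\partial/\partial w_j$ satisfies $\tilde\theta_i(\tilde s)=t^c\epsilon_i$. For $t\neq0$ the components of $\tilde s$ are coordinates near $w=0$, in which $\tilde\theta_i=t^c\,\partial/\partial x_i$. Hence $g_\alpha=(\tilde\theta^\alpha g_0)|_{w=0}$ defines a lift of any order.

\smallskip
In the first alternative of Lemma \ref{gradient}(2), the set $Y\setminus Y'$ has codimension at least $3$, and \eqref{pd} finishes the proof. So assume that $d=3$ and $\sigma|_{Y_0}=h\ell$. Let $D\subset X$ be the prime divisor defined by $h$.

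\smallskip
\emph{Step 2: a nonzero obstruction gives a vector field along $\hat D$.} The sheaf $\cQ_J$ is coherent and $\C^*$-equivariant, and $X$ is compact. So a fixed power of $t$ kills all germs of $\cQ_J$ supported on $Y_0$. Let $\nu$ be minimal such that $t^\nu o(g_0)=0$ for all germs $g_0$, and suppose that $\nu\geq1$.

Lift $g_0$ to a $(J-1)$-jet $g$, extend $t^\nu g$ to a $J$-jet, and let $T\in S^J$ be its part of order $J$. The kernel of $\delta_J$ is generated by $\sigma^J=(\sigma^\alpha)_{|\alpha|=J}$. So $T$ is determined by $g_0$ modulo $t^\nu S^J$ and $\sigma^J$.

By Step 1, $T|_{Y_0}$ is a multiple of $\sigma^J$ on $Y_0\cap Y'$. Since $\ell$ vanishes only in codimension at least $2$, it follows that
\[
T|_{Y_0}=\lambda(g_0)\,\ell^J
\]
for a holomorphic function $\lambda(g_0)$ on $Y_0$, which is well defined modulo $h^J$.

The map $\lambda$ is $\C$-linear and kills multiples of $t$. In the Leibniz formula for the part of order $J$ of $t^\nu gg'$, every term apart from $g_0T'$ and $g_0'T$ is divisible by $t^\nu$. So $\lambda$ is a derivation
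\[
\lambda\colon\cO_{Y_0}\to\cO_{Y_0}/(h^J).
\]
It is not zero. Otherwise we could always subtract a multiple of $\sigma^J$ from $T$ and then divide the jet by $t$, contrary to the choice of $\nu$.

The construction is $\C^*$-equivariant. Passing from $g_0$ to $T$ lowers weights by $J$, and $\ell^J$ has weight $J$. So $\lambda$ has weight $-2J$. Let $i<J$ be maximal such that $\lambda$ takes values in $(h^i)/(h^J)$. Then $\theta=h^{-i}\lambda \bmod h$ is a nonzero section of $T_{Y_0}|_{\hat D}$ of weight $-2J-i\leq-2$.

\smallskip
\emph{Step 3: conclusion.} The functions $\theta(h)$ and $\theta(s_l)$ on $\hat D$ have negative weight, so they vanish by Lemma \ref{positive}(2). Thus $\theta$ is tangent to $\hat D$ and kills $s$. A general point $y\in\hat D$ satisfies $s(y)\neq0$, $\theta(y)\neq0$ and $y\notin\hat B$. By Lemma \ref{orbit} the weight of $\theta$ is $-1$, a contradiction. Hence $\nu=0$.
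\end{proof}

For $b\in Y_0$ consider the inverse limit over $J$ of the rings of germs of $J$-jets at $b$. The proof above shows that every $(J-1)$-jet extends to a $J$-jet. Lifting local coordinates and using the description of $\ker\delta_J$, we identify this limit with $\cO_{Y,b}[[f_1,\dots,f_k]]$. Reducing modulo $t$ and completing, we obtain a formal power series ring in $N+1$ variables,
\[
R_b\simeq\widehat\cO_{Y_0,b}[[f_1,\dots,f_k]].
\]
The formulas $(\theta_ig)_\alpha=g_{\alpha+\epsilon_i}$ and $(Eg)_\alpha=Eg_\alpha+|\alpha|g_\alpha$ define derivations on jets, and hence on $R_b$. For $v\in\C^{N+1}$ put $\theta_v=\sum v_i\theta_i$. Then
\begin{equation}\label{brackets}
[\theta_v,\theta_{v'}]=0,\qquad[E,\theta_v]=-\theta_v.
\end{equation}
When an element of $R_b$ is composed with a map to $Y_0$, it is first reduced modulo $f_1,\dots,f_k$.

\subsection{Lines in the central fibre}

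We turn to Lemma \ref{czero}. \emph{For the rest of the paper we suppose that $c\geq1$.}

For a jet $g$ write $\nabla g=(\theta_0g,\dots,\theta_Ng)$. For $y\in Y_0$ let
\[
\Lambda_y=\{\nabla g(y): g\text{ a germ of a $1$-jet at }y\}\subset\C^{N+1}.
\]
This is the space of values at $y$ of the equivariant coherent sheaf $\{a: a\cdot ds\in t^c\Omega\}$. It depends only on the image of $y$ in $X$. By \eqref{jet},
\begin{equation}\label{conormal}
a\cdot ds=0\ \text{ on }T_yY_0\qquad\text{for all }a\in\Lambda_y.
\end{equation}

The space $\Lambda_y$ contains the rows of $\sigma(y)$. For general $y$ it is strictly larger than their span. Indeed, otherwise we could subtract a combination of these rows from each $\nabla g$ and divide by $t$, so that $c$ would not be minimal.

If $p\in\C^{N+1}$ satisfies $\sigma(y)\cdot p=0$, then $g_0\mapsto\nabla g(y)\cdot p$ does not depend on the lift $g$. It is a tangent vector
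\[
\theta_p(y)\in T_yY_0.
\]
For general $y$ the linear map $p\mapsto\theta_p(y)$ is nonzero, by the previous paragraph.

Let $q_y=H(s(y))$ if $\mu=c$, in which case $d=3$, and let $q_y=0$ otherwise. The functions $s_i$ and the entries of $\sigma$ lift to the jets of $x_i$ and to the jets $\theta_if_j$. This gives
\begin{equation}\label{derivatives}
\theta_p(s)=0,\qquad\theta_p(\sigma)=q_y(p,\cdot).
\end{equation}
Therefore $\theta_p$ is tangent to the cone
\[
\Sigma_p=\{y\in Y_0:\sigma(y)\cdot p=0,\ q_y(p,p)=0\}.
\]
It is a vector field of weight $-1$ on $\Sigma_p$, to which Lemma \ref{orbit} applies.

Let $Y^\circ\subset Y_0$ be the dense open set where $s\neq0$, where $\sigma$ has rank $k$ and, if $\mu=c$, where $q_y\neq0$. Let $\cP$ be the set of pairs $(y,p)$ with $y\in Y^\circ\cap\Sigma_p$. If $\mu=c$, we require in addition that $q_y(p,\cdot)$ and $\sigma(y)$ be linearly independent.

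The projection $\pr\colon\cP\to Y^\circ$ is a submersion. Its fibre over $y$ is $\ker\sigma(y)$ if $\mu<c$. If $\mu=c$, the fibre is a dense open subset of a quadric cone in the hyperplane $\ker\sigma(y)$, and this quadric has rank at least $3$ by \eqref{hessian}. In both cases the fibre is connected and spans $\ker\sigma(y)$. So $\cP$ is a connected manifold, and $\theta_p(y)\neq0$ for general $(y,p)\in\cP$.

For $(y,p)\in\cP$ let $\varphi_{y,p}\colon\C\to\Sigma_p$ be the integral curve of $\theta_p$ through $y$. By \eqref{derivatives}, $s$ is constant along it and $\sigma(\varphi_{y,p}(\tau))=\sigma(y)+\tau q_y(p,\cdot)$. So these curves define a complete holomorphic flow on $\cP$. For $z\neq0$ put
\[
\Phi(y,p,z)=z\cdot\varphi_{y,p}(1/z),\qquad\Phi_z(y,p)=\bigl(\Phi(y,p,z),p\bigr).
\]
Each $\Phi_z$ is an automorphism of $\cP$. In particular $\Phi(\cdot,\cdot,z)=\pr\circ\,\Phi_z$ is a submersion.

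For $r\in H^0(X,L^j)$, Lemma \ref{orbit} shows that
\[
r(\varphi_{y,p}(\tau))=\sum_{i=0}^j(\theta_p^i\,r)(y)\,\frac{\tau^i}{i!}.
\]
The coefficients are homogeneous in $y$. Locally they can be computed from a lift of $r$ to a $j$-jet, so they are polynomials in $p$ with holomorphic coefficients. Finitely many sections $r$ map $Y_0$ bimeromorphically onto its image. Hence $\Phi$ is meromorphic.

It follows that $\Phi$ is holomorphic at the general point of $\cP\times\{0\}$. By Lemma \ref{orbit} its value there,
\[
b(y,p)=\Phi(y,p,0),
\]
lies in $Y_0$. By \eqref{ode} we have $\theta_p=E\neq0$ at this point, so $\Lambda_{b(y,p)}\neq0$. Let $m\geq1$ be the dimension of this space for general $(y,p)$. We obtain a meromorphic map
\[
\psi\colon\cP\dashrightarrow\operatorname{Gr}(m,N+1),\qquad\psi(y,p)=\Lambda_{b(y,p)}.
\]

The point $b(y,p)$ does not change if $y$ is rescaled or moved along $\varphi_{y,p}$. Hence
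\begin{equation}\label{invariance}
\psi\circ\Phi_z=\psi.
\end{equation}
Furthermore $s(\Phi(y,p,z))=z\,s(y)$. Applying \eqref{conormal} to the vector $\partial\Phi/\partial z$ at $z=0$, we find
\begin{equation}\label{orthogonal}
a\cdot s(y)=0\qquad\text{for all }a\in\psi(y,p).
\end{equation}
Our goal is to prove that $\psi$ is constant.

\subsection{The end point of a general line}

\begin{lem}\label{formal}
Let $(y_0,p_0)\in\cP$ be general and let $b=b(y_0,p_0)$. There is an $m\times(N+1)$ matrix $\kappa$ over $\widehat\cO_{Y_0,b}$, of rank $m$ at $b$, such that the rows of $\kappa\circ\Phi$ span $\psi$ in the formal neighbourhood of $(y_0,p_0,0)$ in $\cP\times\C$.
\end{lem}

\begin{proof}
Write $R=R_b$, $\theta=\theta_{p_0}$ and $\gamma(z)=\Phi(y_0,p_0,z)$. At $b$ we have $\theta=E\neq0$. By the formal flow box theorem,
\[
R=A[[u]],\qquad\theta u=1,\qquad A=\ker\theta=\C[[g_1,\dots,g_N]].
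\]
By \eqref{brackets}, $E$ and all $\theta_v$ preserve $A$. Moreover $E$ preserves the maximal ideal $\fm$ of $A$, because $(Eg)(b)=(\theta g)(b)=0$ for $g\in A$.

\begin{claim}
The eigenvalues of $E$ on $\fm/\fm^2$ are non-negative integers.
\end{claim}

Put $\vartheta=E-\theta$. Consider derivations $\xi\colon R\to\C[[z]]$ along $\gamma$, that is, formal vector fields along this arc. Call $\xi$ \emph{invariant} if $z\partial_z\,\xi(g)=\xi(\vartheta g)$ for all $g\in R$. Equation \eqref{ode} says that
\begin{equation}\label{flow}
z\partial_z(g\circ\Phi)=(Eg-\theta_pg)\circ\Phi\qquad(g\in R).
\end{equation}
Write $\xi_v(g)=(\theta_vg)\circ\gamma$. From \eqref{flow} and \eqref{brackets} we get
\[
z\partial_z\,\xi_v(g)=\xi_v(\vartheta g)-\xi_v(g),
\]
so $z\xi_v$ is invariant for every $v\in\C^{N+1}$.

Next let $(\eta,v)$ be a tangent vector to $\cP$ at $(y_0,p_0)$, and let $\xi_{\eta,v}(g)$ be the derivative of $g\circ\Phi$ in this direction. Differentiating \eqref{flow} gives
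\[
z\partial_z\,\xi_{\eta,v}(g)=\xi_{\eta,v}(\vartheta g)-\xi_v(g),
\]
so $\xi_{\eta,v}-\xi_v$ is invariant.

For $z\neq0$ the vectors $\xi_{\eta,v}$ span $T_{\gamma(z)}Y_0$, because $\Phi(\cdot,\cdot,z)$ is a submersion. The $\xi_v$ span the $k$ remaining directions, because $\xi_v(f)=\sigma(\gamma(z))\cdot v$ and $\sigma(\gamma(z))$ has rank $k$. Hence the invariant derivations span all derivations along $\gamma$ over $\C((z))$.

Write $Eg_i=P_i(g_1,\dots,g_N)$. If $\xi$ is invariant, the vector $x=(\xi(g_i))_i$ solves
\[
zx'=Mx,\qquad M=(\partial P_i/\partial g_j)\circ\gamma.
\]
We have thus found $N$ independent power series solutions. The matrix $M(0)$ describes the action of $E$ on $\fm/\fm^2$, so the claim follows from Lemma \ref{fuchs}.

\smallskip
Decompose each $A/\fm^j$ into generalized eigenspaces of $E$ and pass to the limit. By the claim this gives
\[
A=\prod_{w\geq0}A_w,
\]
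where $E-w$ is topologically nilpotent on $A_w$, and $A_w\subset\fm$ for $w\geq1$. We may choose each $g_i$ in some $A_w$. By \eqref{brackets}, $\theta_v$ maps $A_w$ to $A_{w-1}$. In particular
\begin{equation}\label{killed}
\theta_vA_0=0\qquad\text{for all }v.
\end{equation}

We have $(E-1)u\in A$, and $E-1$ is invertible on $\prod_{w\neq1}A_w$. After adding an element of $A$ to $u$, we may therefore assume that $(E-1)u\in A_1$. Then $\theta_vu\in A$ and $E\theta_vu=\theta_v(E-1)u\in A_0$. So $\theta_vu\in A_0$.

The functions $u-u(b),g_1,\dots,g_N$ are coordinates of $R$. Hence $\Lambda_b$ is spanned by the values at $b$ of $\nabla u,\nabla g_1,\dots,\nabla g_N$. If $g_i\in A_w$ with $w\neq1$, then $\nabla g_i(b)=0$. All the other vectors in this list have entries in $A_0$. Choose $m$ of them whose values form a basis of $\Lambda_b$, and let $\kappa$ be the matrix with these rows, reduced modulo $f_1,\dots,f_k$.

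For $g\in A_0$, equations \eqref{flow} and \eqref{killed} give
\[
(z\partial_z)^j(g\circ\Phi)=(E^jg)\circ\Phi.
\]
The right hand side tends to zero formally as $j\to\infty$. So $g\circ\Phi$ does not depend on $z$, and therefore $\kappa\circ\Phi=\kappa(b(y,p))$.

By the chain rule, the rows of $\kappa$ are formal linear combinations of vectors $\nabla g$ with $g$ a germ of a $1$-jet. So the rows of $\kappa(b(y,p))$ lie in $\psi(y,p)$. They are independent and there are $m$ of them, so they span it.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Lemma \ref{czero}]
We first show that $\psi(y,p)$ does not depend on $p$. Take $(y_0,p_0)$ as in Lemma \ref{formal}. Let $\zeta$ be a germ of a holomorphic vector field on $\cP\times\C$ at $(y_0,p_0,0)$ with $d\Phi(\zeta)=0$ and $dz(\zeta)=0$. Then $\zeta$ kills $\kappa\circ\Phi$, and hence it kills the holomorphic map $\psi$.

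Such fields span the kernel of $(d\Phi,dz)$ at general nearby points. So, for general small $z$, the differential of $\psi$ vanishes along the fibres of $\pr\circ\,\Phi_z$ on a non-empty open set. By \eqref{invariance} and the identity theorem, it vanishes along the fibres of $\pr$. These fibres are connected, and $\psi$ is invariant under rescaling $y$. Therefore
\[
\psi(y,p)=\bar\psi(y)
\]
for a meromorphic map $\bar\psi\colon X\dashrightarrow\operatorname{Gr}(m,N+1)$. By \eqref{invariance} we have $\bar\psi\circ\Phi=\psi$.

Suppose that $\bar\psi$ is not constant. Take a standard affine chart of the Grassmannian containing the general value of $\bar\psi$. Some coordinate of the chart pulls back to a non-constant meromorphic function on $X$. As $\Pic X=\Z L$, this function has the form
\[
r/r',\qquad r,r'\in H^0(X,L^j),\quad j\geq1,
\]
where $Z=\{r=r'=0\}$ has codimension at least $2$.

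The map $\cP\times\C\to Y_0$, $(y,p,\tau)\mapsto\varphi_{y,p}(\tau)$, is a submersion. So the preimage of $\hat Z$ has codimension at least $2$, and its projection to $\cP$ has measure zero. Choose a general $(y_0,p_0)$ outside this projection, and put $b=b(y_0,p_0)$ and $\varphi=\varphi_{y_0,p_0}$.

Along $\varphi$ the function $r$ is a constant multiple of $r'$, and the two have no common zero. So the polynomial $r'\circ\varphi$ has no zeros and is constant. Consequently $r'(\Phi(y_0,p_0,z))=z^jr'(y_0)$, which gives
\[
r'(b)=0.
\]

On the other hand, Lemma \ref{formal} provides $g\in\widehat\cO_{Y_0,b}$ with $(r-gr')\circ\Phi=0$. By Lemma \ref{injective} we have $r=gr'$. Thus $r'$ divides $r$ in $\widehat\cO_{Y_0,b}$, and by faithful flatness also in $\cO_{Y_0,b}$. Since $r'(b)=0$, the set $\hat Z$ contains a germ of a divisor at $b$. This is impossible.

So $\bar\psi$ is constant. Its value is a nonzero subspace of $\C^{N+1}$. By \eqref{orthogonal}, any nonzero vector in it is a linear relation among $s_0|_X,\dots,s_N|_X$. This contradicts Lemma \ref{setup}(2). The assumption $c\geq1$ was therefore false.
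\end{proof}

\end{document}
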